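\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\reg}{{\rm reg}}

\title{Holomorphic Volume Forms, Finite Orbits,\\ and the Hebey--Vaugon Conjecture in CR Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the CR version of the Hebey--Vaugon conjecture. Let $M^{2m+1}$ be a closed, strictly pseudoconvex CR manifold, embeddable if $m=1$, and let $G$ be a compact group of CR automorphisms whose smallest orbit has $k<\infty$ points. Then the $G$-equivariant Yamabe constant is strictly smaller than $k^{1/(m+1)}$ times the Yamabe constant of the sphere, unless $M$ is the sphere and $k=1$. It follows that every compact group of CR automorphisms preserves a contact form of constant Webster scalar curvature. The proof applies a Schr\"odinger--Lichnerowicz-type formula on the canonical bundle to extremal holomorphic forms of the Stein filling.

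\medskip\noindent
\emph{2020 Mathematics Subject Classification:} 32V20; 53C21; 32U35; 32L20
\end{abstract}

\section{Introduction}\label{Sec1}

The inequality
\[
Y(N,[g])<Y\big(S^d\big)
\]
of Aubin and Schoen holds for every closed Riemannian manifold of dimension $d\geq3$ that is not conformal to the round sphere. It keeps minimizing sequences for the Yamabe functional from concentrating, and so yields metrics of constant scalar curvature. For metrics invariant under a compact group $G$, concentration occurs along orbits. The threshold is then $k^{2/d}Y(S^d)$, where $k$ is the least cardinality of an orbit. Hebey and Vaugon conjectured that the \emph{equivariant Yamabe constant} lies below this threshold, unless $N$ is the sphere and $G$ has a fixed point (see \cite{HV,Mad}).

Jerison and Lee \cite{JL1} developed the Yamabe problem for strictly pseudoconvex CR manifolds $M^{2m+1}$. In \cite{Ho} Ho introduces the equivariant constant $Y_G(M)$ and proves $Y_G(M)\leq k^{1/(m+1)}Y(S^{2m+1})$. He shows that strict inequality gives an invariant contact form of constant Webster scalar curvature, and he proposes the CR version of the Hebey--Vaugon conjecture (see also the discussions in \cite{AHP,LST}).

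The classical strict inequalities in CR geometry use test functions which concentrate at a well-chosen point. In \cite{JL3} this is a point where the Chern tensor does not vanish. In \cite{CC,CCY,CMY1} the manifold is spherical or three-dimensional, and a positive mass theorem is applied. A group action removes this freedom of choice. The point has to lie on a smallest orbit, and there the Chern tensor may vanish to any order. We know of no earlier result that covers such orbits.

Upper bounds for Webster curvature also arise from holomorphic data. In \cite{Lei} Leitner studies the Kohn--Dirac operator on $(0,q)$-forms twisted by powers of the canonical bundle $\mathcal K$ (cf.\ \cite{Pet,Tan}). When the twist is matched to the degree, the Ricci form drops out of the Schr\"odinger--Lichnerowicz-type formula. A non-trivial Kohn--Rossi class then obstructs positive Webster scalar curvature for all contact forms at once. This works for $0<q<m$. For $q=0$ the matching twist is $\mathcal K$ itself and the formula degenerates. What survives is an identity for the derivative in the characteristic direction, which again involves the scalar curvature only.

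We use this extremal case to prove the conjecture. Let $M$ be closed, connected and strictly pseudoconvex, and embeddable if $m=1$. We show that for every compact group $G$ of CR automorphisms with $k<\infty$
\[
Y_G(M)<k^{\frac1{m+1}}\,Y\big(S^{2m+1}\big),
\]
unless $M$ is the standard sphere and $k=1$. No assumption is made on the Chern tensor or on the existence of a spin structure. This solves the equivariant CR Yamabe problem in all dimensions $\geq5$, and for embeddable manifolds in dimension $3$. In dimension $3$ the inequality can fail without embeddability.

In our argument the part of the harmonic spinors is played by holomorphic volume forms on the Stein filling of $M$. We push a smallest orbit into the filling and take forms of least boundary norm with prescribed jets along it. Berndtsson's convexity theorem \cite{Ber}, used in the manner of \cite{BL,GZ}, bounds their derivative in the characteristic direction by the normal derivative of a pluricomplex Green function. The total mass of that function counts the points of the orbit. (A filling is also used by Takeuchi \cite{Tak} to find the sign of the CR Paneitz operator. For related comparisons of Hardy and Bergman norms see \cite{Guan}.)

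Sections \ref{Sec2} and \ref{Sec3} fix notation and recall the formula on $\mathcal K$. In Section \ref{Sec4} we transfer this formula to a collar in the filling. Section \ref{Sec5} constructs approximate Green functions. The basic inequality for extremal forms is derived in Section \ref{Sec6} (see Proposition \ref{key}). In Section \ref{Sec7} we prove the conjecture (see Theorem \ref{main} and Corollary \ref{HVconj}), and Section \ref{Sec8} contains examples.

\section{Pseudo-Hermitian geometry and Yamabe constants}\label{Sec2}

Throughout, $M$ is a closed, connected, strictly pseudoconvex CR manifold of dimension $2m+1\geq3$, which is CR embeddable in some $\CC^N$. For $m\geq2$ embeddability is automatic \cite{BdM}. We put
\[
n:=m+1,\qquad p:=\frac{2n}{m},\qquad d^c:=\frac i2\big(\bar\partial-\partial\big),
\]
so that $dd^c=i\partial\bar\partial$.

Let $\theta$ be a pseudo-Hermitian form with characteristic (Reeb) vector $T$ and volume form $dV_\theta=\theta\wedge(d\theta)^m$. We use local frames $Z_1,\dots,Z_m$ of $T_{10}$ whose dual forms satisfy $d\theta=i\sum\theta^\alpha\wedge\bar\theta^\alpha$. The Webster--Tanaka connection is given by
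\begin{equation}\label{structure}
d\theta^\alpha=\sum_\beta\theta^\beta\wedge\omega^\alpha_\beta+\theta\wedge\tau^\alpha,
\end{equation}
where each $\tau^\alpha$ is a combination of the $\bar\theta^\beta$. The trace $\omega=\sum\omega^\alpha_\alpha$ is imaginary, and $d\omega\equiv\sum R_{\alpha\bar\beta}\theta^\alpha\wedge\bar\theta^\beta$ modulo $\theta$ (see \cite{Lee}). The \emph{Webster scalar curvature} is $R=\sum R_{\alpha\bar\alpha}$. We write $\nabla^2_{V,W}=\nabla_V\nabla_W-\nabla_{\nabla_VW}$ and
\[
\Delta_b=\sum_\alpha\big(\nabla^2_{Z_\alpha,\bar Z_\alpha}+\nabla^2_{\bar Z_\alpha,Z_\alpha}\big),\qquad
L_\theta=-\Big(2+\frac2m\Big)\Delta_b+R .
\]
For $\tilde\theta=v^{2/m}\theta$ we have
\begin{equation}\label{conf}
\tilde R=v^{-1-2/m}L_\theta v,\qquad dV_{\tilde\theta}=v^p\,dV_\theta .
\end{equation}
The quadratic form $E(v)=\int_M vL_\theta v\,dV_\theta$ extends to the Folland--Stein space $W^1$ of $L^2$-functions with horizontal derivatives in $L^2$. This space embeds continuously in $L^p$ and compactly in $L^2$. We use the same notation for sections of vector bundles. Non-negative, non-zero weak solutions $v\in W^1$ of $L_\theta v=cv^{p-1}$ are smooth and positive (see \cite{JL1}).

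Now let $G$ be a compact group of CR automorphisms. By averaging we find a $G$-invariant $\theta$. The \emph{equivariant Yamabe constant} is
\[
Y_G(M):=\inf\Big\{\frac{E(v)}{\|v\|_p^2}\colon\ 0\neq v\in W^1\text{ real and $G$-invariant}\Big\}.
\]
By \eqref{conf} it is the infimum of $\operatorname{vol}(\tilde\theta)^{-m/n}\int\tilde R\,dV_{\tilde\theta}$ over the invariant forms $\tilde\theta$.

On the unit sphere $S\subset\CC^n$ the form $d^c|z|^2$ has $R=mn$ and volume $(2\pi)^n$. By \cite{JL2} it is a minimizer for the trivial group, so that
\[
Y(S)=2\pi mn .
\]
Every compact group of CR automorphisms of $S$ is conjugate to a subgroup of ${\rm U}(n)$. Hence $Y_G(S)=Y(S)$.

Let $k\in\{1,2,\dots,\infty\}$ be the least cardinality of a $G$-orbit in $M$. The following result is used only for Corollary \ref{exist}.

\begin{Theorem}[Ho \cite{Ho}]\label{HoThm}
If $Y_G(M)<k^{1/n}Y(S)$, in particular if $k=\infty$, then $M$ carries a $G$-invariant pseudo-Hermitian form of constant Webster scalar curvature.
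\end{Theorem}

\section{The canonical bundle and the Kohn Laplacian}\label{Sec3}

The canonical bundle $\mathcal K$ has the local unit section $\zeta=\theta\wedge\theta^1\wedge\dots\wedge\theta^m$, with $\nabla\zeta=-\omega\otimes\zeta$. The horizontal derivative splits as $\nabla_{10}\oplus\nabla_{01}$. By \eqref{structure} we have $d\zeta=-\omega\wedge\zeta$. Thus a section $s$ of $\mathcal K$ is a closed form if and only if $\nabla_{01}s=0$. We then call $s$ a \emph{CR section}.

The torsion of $\nabla$ takes the value $i\delta_{\alpha\beta}T$ on $(Z_\alpha,\bar Z_\beta)$. For a smooth CR section the Ricci identity therefore reads
\begin{equation}\label{ricci}
\nabla^2_{\bar Z_\beta,Z_\alpha}s=R_{\alpha\bar\beta}\,s+i\delta_{\alpha\beta}\nabla_Ts .
\end{equation}
We take the trace and pair with $s$. This gives
\begin{equation}\label{SL}
m\re\langle-i\nabla_Ts,s\rangle=|\nabla_{10}s|^2+R|s|^2-\frac12\Delta_b|s|^2 .
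\end{equation}
Up to normalization, this is the formula for $\nabla_T$ in \cite[Section~8]{Lei}, applied to the extremal bundle $\Sigma^m\cong\mathcal K$ of weight $-(m+2)$.

We also need the Kohn Laplacian $\square_b=\bar\partial_b^*\bar\partial_b$ on functions, with quadratic form $\int\sum|\bar Z_\alpha f|^2dV_\theta$. Since $M$ is embeddable, $\square_b$ has closed range, the smooth CR functions are dense in its $L^2$-kernel, and its positive spectrum is discrete (see \cite{BE,Kohn,LSW}). We denote the first positive eigenvalue by $\lambda_1(\square_b)$.

\begin{Theorem}\label{Obata}
If $R_{\alpha\bar\beta}=n\delta_{\alpha\beta}$, then $\lambda_1(\square_b)\geq m$. Equality holds only if $M$ is CR equivalent to $S$.
\end{Theorem}

For $m\geq2$ this is a case of the Lichnerowicz--Obata theorem of Li, Son and Wang \cite{LSW}. For $m=1$ the estimate is due to Chanillo, Chiu and Yang \cite{ChCY} and the rigidity to Case and Yang \cite{CY}. These two papers assume that the CR Paneitz operator is non-negative, which holds for embeddable $M$ by \cite{Tak}.

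\section{Stein fillings and collars}\label{Sec4}

By \cite[Theorem~8.1]{Lem}, $M$ bounds a strictly pseudoconvex domain in a projective manifold. We take the Remmert reduction of a slightly larger domain. This gives a normal Stein space $X'\subset\CC^N$ of dimension $n$ and a Stein domain $X\Subset X'$ with boundary $M$. The singular points of $X'$ are finite in number and lie in $X$. We may write $X=\{\rho_0<0\}$, where $\rho_0$ is a smooth plurisubharmonic function on $X'$. Near $M$ it is a strictly plurisubharmonic defining function, and outside a neighbourhood of $M$ it is constant.

Smooth CR functions on $M$ extend holomorphically to $X$, smoothly up to $M$ \cite{KR}. The extension is continuous for the $C^\infty$-topologies by the open mapping theorem. In particular, each $\gamma\in G$ extends to a holomorphic map $\overline X\to\CC^N$. Its image lies in $X'$, because the equations of $X'$ are satisfied along $M$. The image lies in $\overline X$ by the maximum principle for $\rho_0$. So $G$ acts on $\overline X$ by biholomorphisms.

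Let $\rho$ be any smooth defining function of $M$ which is negative inside. Near $M$ the form $\theta:=d^c\rho$ restricts to a pseudo-Hermitian form on each level set $M_t=\{\rho=t\}$. Following \cite{GL}, let $\xi$ be the $(1,0)$-field with $\partial\rho(\xi)=1$ which is $\partial\bar\partial\rho$-orthogonal to $\ker\partial\rho$. If $(\partial\rho,\theta^1,\dots,\theta^m)$ is the coframe dual to $(\xi,Z_1,\dots,Z_m)$, then
\begin{equation}\label{coframe}
d\theta=i\sum_\alpha\theta^\alpha\wedge\bar\theta^\alpha+ir\,\partial\rho\wedge\bar\partial\rho,\qquad r:=\partial\bar\partial\rho\big(\xi,\bar\xi\big).
\end{equation}
The characteristic vector of $M_t$ is $T=i(\xi-\bar\xi)$. The real field $\nu:=\frac12(\xi+\bar\xi)$ satisfies
\begin{equation}\label{nu}
\nu\rho=1,\qquad \theta(\nu)=0,\qquad \mathfrak L_\nu\theta=r\theta,\qquad \nu=\bar\xi-\frac i2T .
\end{equation}

\begin{Lemma}\label{orbit}
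If $k<\infty$, then some $G$-orbit in the regular part $X_\reg$ has at most $k$ points.
\end{Lemma}

\begin{proof}
By averaging we may take $\rho$ invariant. Then $\nu$ is invariant. Let $y\in M$ have an orbit of $k$ points. Its stabilizer fixes the integral curve of $\nu$ through $y$ pointwise, and this curve enters $X_\reg$.
\end{proof}

Now let an arbitrary pseudo-Hermitian form $\theta$ on $M$ be given, and choose $\rho$ with $d^c\rho|_{TM}=\theta$. Passing to $\rho+a\rho^2$ changes $r|_M$ by $2a$, so we can arrange $r|_M=0$. Passing to $F(\rho)$ replaces $r$ by $(F'r+F'')/F'^2$. With $F(t)=t-ct^3$ and $c$ large we obtain
\begin{equation}\label{goodrho}
r=0\ \text{ on }M,\qquad r\geq0\ \text{ on a collar }U=\{-t_0\leq\rho\leq0\}.
\end{equation}
For each $\theta$ we fix such a $\rho$, and we shrink $U$ whenever necessary. By \eqref{coframe}, $\rho$ is plurisubharmonic on $U$. Extended by the constant $-t_0$, it is plurisubharmonic on $X$. We put $X_t:=\{\rho<t\}$ for $-t_0<t\leq0$.

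A holomorphic $n$-form $\sigma$ defines the measure $\Omega(\sigma):=m!\,i^{n^2}\sigma\wedge\bar\sigma$. Its restriction $s_t$ to $M_t$, $t<0$, is a CR section of the canonical bundle of $M_t$. In the collar we have
\begin{equation}\label{coarea}
\Omega(\sigma)=|s_t|^2\,d\rho\wedge\theta\wedge(d\theta)^m .
\end{equation}
For a smooth real function $\psi$ on $U$ with $\psi|_M=0$ we put
\[
B^\psi_t(\sigma):=\int_{M_t}|s_t|^2e^{-\psi}dV_\theta .
\]

\begin{Lemma}\label{variation}
There is a smooth function $Q$ on $U$, independent of $\sigma$, such that $Q|_M=R-m\,\nu\psi$ and
\[
m\frac{d}{dt}B^\psi_t(\sigma)=\int_{M_t}\big(|\nabla_{10}s_t|^2+Q|s_t|^2\big)e^{-\psi}dV_\theta,\qquad -t_0<t<0.
\]
\end{Lemma}

\begin{proof}
Write $\sigma=f\,\partial\rho\wedge\theta^1\wedge\dots\wedge\theta^m$. Then $s_t=if\zeta$, and $\nabla_Ts_t$ corresponds to $f_0:=Tf-\omega(T)f$. Since $\sigma$ is holomorphic, $\mathfrak L_{\bar\xi}\sigma=0$, that is,
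\[
\bar\xi f=-f\Big(d\partial\rho\big(\bar\xi,\xi\big)+\sum_\alpha d\theta^\alpha\big(\bar\xi,Z_\alpha\big)\Big).
\]
The first term in the bracket is $r$. By \eqref{nu} and \eqref{structure} the sum equals $c-\frac i2\omega(T)$, where $c:=\sum d\theta^\alpha(\nu,Z_\alpha)$. Evaluating $\mathfrak L_\nu d\theta=d(r\theta)$ on $(Z_\alpha,\bar Z_\alpha)$ and summing, we find $2\re c=mr$. Hence $\nu f=-(r+c)f-\frac i2f_0$, and
\[
\nu|f|^2=\re\langle-i\nabla_Ts_t,s_t\rangle-(m+2)r|f|^2 .
\]
By \eqref{nu} we also have $\mathfrak L_\nu(\theta\wedge(d\theta)^m)=nr\,\theta\wedge(d\theta)^m$. Therefore
\[
\frac d{dt}B_t^\psi(\sigma)=\int_{M_t}\big(\re\langle-i\nabla_Ts_t,s_t\rangle-(r+\nu\psi)|s_t|^2\big)e^{-\psi}dV_\theta .
\]
We insert \eqref{SL} and integrate $\Delta_b$ by parts on $M_t$. The formula follows with
\[
Q=R-mr-m\,\nu\psi-\frac12e^{\psi}\Delta_b\big(e^{-\psi}\big).
\]
On $M$ the second term vanishes by \eqref{goodrho}, and the last term vanishes because $\psi|_M=0$.
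\end{proof}

\section{Green functions of finite orbits}\label{Sec5}

Let $O\subset X_\reg$ be a finite $G$-invariant set with $\kappa\geq1$ points.

\begin{Definition}
A plurisubharmonic function $u\leq0$ on $X_\reg$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] $u$ is smooth on a closed collar of $M$ and $u|_M=0$,
\item[(b)] $u\leq\log|z|^2+O(1)$ in holomorphic coordinates $z$ centred at each point of $O$.
\end{enumerate}
Its \emph{normal derivative} with respect to $\theta$ is the function $h\geq0$ on $M$ given by $d^cu|_{TM}=h\theta$.
\end{Definition}

In the notation of Section \ref{Sec4} we have $h=\nu u$. If $\theta$ is replaced by $v^{2/m}\theta$, then $h$ is replaced by $v^{-2/m}h$. The measure $h^ndV_\theta=d^cu\wedge(dd^cu)^m$ does not depend on $\theta$. For the pluricomplex Green function it is Demailly's boundary measure \cite{Dem}. We use smooth approximations of that function.

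\begin{Proposition}\label{green}
Let $\theta$ be $G$-invariant. There are a constant $C$ and admissible functions $u_\delta$, $0<\delta\leq1$, whose normal derivatives $h_\delta$ are $G$-invariant and satisfy
\[
0\leq h_\delta\leq C,\qquad \int_Mh_\delta^n\,dV_\theta\leq(2\pi)^n\kappa+C\delta .
\]
\end{Proposition}

\begin{proof}
By Hironaka's theorem \cite{Hir} there is an ideal sheaf, trivial off the singular points, whose blow-up is smooth. Let $e=(e_1,e_2,\dots)$ be finitely many holomorphic functions which generate it near $\overline X$. Let $f=(f_1,f_2,\dots)$ likewise generate the ideal of $O$. Blowing up both ideals in $\overline X$ gives a compact complex manifold $\widetilde X$ with boundary $M$. It is embedded by $(w,[f],[e])$, where $w$ denotes the coordinates of $\CC^N$. We put
\[
\chi_\delta:=|w|^2+\log|f|^2+\delta\log|e|^2 .
\]
The form $dd^c\chi_\delta$ extends from the complement of the exceptional set to a smooth form $\varpi_\delta$ on $\widetilde X$. For $\delta>0$ this form is K\"ahler.

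Consider the Dirichlet problem
\[
(\varpi_\delta+dd^c\varphi)^n=\delta\,\varpi_\delta^n\ \text{ on }\widetilde X,\qquad
\varpi_\delta+dd^c\varphi>0,\qquad \varphi|_M=-\chi_\delta .
\]
Let $\beta$ be a cut-off function which equals $1$ near $M$ and is supported in a thin collar. For $C_0$ large and independent of $\delta$, the function $\underline\varphi=C_0\rho_0-\beta\chi_\delta$ is plurisubharmonic. So it is a smooth subsolution with the correct boundary values. On a compact Hermitian manifold with boundary, such a subsolution implies the existence of a solution $\varphi\geq\underline\varphi$ which is smooth up to the boundary \cite[Theorem~1.1]{GuLi}.

The function $u=\chi_\delta+\varphi$ is plurisubharmonic on $\widetilde X$ and vanishes on $M$. Hence $u\leq0$, and $u$ is admissible. Near $M$ we have $u\geq C_0\rho_0$, which bounds the normal derivative $h$ independently of $\delta$.

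By Stokes' theorem the number
\[
I_\delta:=\int_Md^c(\chi_\delta+\varphi')\wedge(\varpi_\delta+dd^c\varphi')^m-\int_{\widetilde X}(\varpi_\delta+dd^c\varphi')^n
\]
is the same for all $\varphi'\in C^\infty(\widetilde X)$. Taking $\varphi'=0$ shows that $I_\delta$ is a polynomial in $\delta$. The function $\chi_0$ is smooth away from $O$. Near a point of $O$ it differs from $\log|z|^2$ by a function which is smooth on the blow-up. So each point of $O$ contributes $\int_Sd^c\log|z|^2\wedge(dd^c\log|z|^2)^m=(2\pi)^n$, and $I_0=(2\pi)^n\kappa$. Taking $\varphi'=\varphi$ now gives
\[
\int_Mh^n\,dV_\theta=I_\delta+\delta\int_{\widetilde X}\varpi_\delta^n=(2\pi)^n\kappa+O(\delta).
\]

Finally, let $u_\delta$ be the average of $u$ over $G$. It is admissible because $O$ is invariant. Its normal derivative is the average of $h$, and averaging increases neither the $L^\infty$-norm nor the $L^n$-norm.
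\end{proof}

\section{Extremal holomorphic forms}\label{Sec6}

In this section $\theta$ is an arbitrary pseudo-Hermitian form, and $\rho$ satisfies \eqref{goodrho}. Let $\mathcal A(X_t)$ be the space of holomorphic $n$-forms on $X_t\cap X_\reg$ with $\int\Omega(\sigma)<\infty$. Square integrable holomorphic $n$-forms extend across proper analytic subsets. In particular, the elements of $\mathcal A(X_t)$ are holomorphic on a resolution of $X_t$, and we apply Montel's theorem there.

\subsection{The boundary norm}

By Lemma \ref{variation} there is a constant $C$ such that $e^{Ct}B_t^0(\sigma)$ is non-decreasing for all $\sigma\in\mathcal A(X)$. Hence
\[
b(\sigma):=\lim_{t\to0}B^0_t(\sigma)=\sup_te^{Ct}B_t^0(\sigma)\in[0,\infty]
\]
exists, and $b$ is lower semicontinuous under locally uniform convergence. For every $\psi$ as in Lemma \ref{variation} we have $B^\psi_t(\sigma)\to b(\sigma)$ as well. Moreover,
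\begin{equation}\label{interior}
\int_X\Omega(\sigma)\leq C'b(\sigma).
\end{equation}
Otherwise, by \eqref{coarea}, some forms of norm $1$ in $\mathcal A(X)$ would tend to $0$ in $L^2(U)$. By Montel's theorem and the identity theorem they would tend to $0$ locally uniformly on the resolution. Then they would tend to $0$ in $\mathcal A(X)$, a contradiction.

It follows that $\mathcal H:=\{\sigma\in\mathcal A(X)\colon b(\sigma)<\infty\}$ is a Hilbert space with squared norm $b$. We write $b(\sigma,\eta)$ for its inner product.

Every $\sigma\in\mathcal H$ has a \emph{boundary value} $s\in L^2(M,\mathcal K)$. To see this, we identify $M_t$ with $M$ by the flow of $\nu$, and we identify the canonical bundles by a smooth bundle map covering this flow. In a holomorphic chart $\sigma=f\,dz_1\wedge\dots\wedge dz_n$, and $\nu f=-\frac i2Tf$ by \eqref{nu}. Integration by parts along $T$ shows that the pairing of $f|_{M_t}$ with a test function is Lipschitz in $t$. Since the $s_t$ are bounded in $L^2$, they converge weakly as $t\to0$. We call the limit $s$.

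\begin{Definition}
For $j\geq0$ let $\mathcal J_j\subset\mathcal H$ be the space of forms whose $j$-jets vanish at all points of $O$. The elements of its orthogonal complement $\mathcal V_j$ are the \emph{extremal forms of order $j$}.
\end{Definition}

The subspace $\mathcal J_j$ is closed by \eqref{interior}. Polynomial $n$-forms on $\CC^N$ restrict to elements of $\mathcal H$ and realize all jets at $O$. Therefore
\begin{equation}\label{dim}
\dim\mathcal V_j=\kappa\binom{n+j}{n}.
\end{equation}
Note that $\mathcal V_j$ does not depend on the choice of an admissible function.

\subsection{Convexity and monotonicity}

We use the optimal Ohsawa--Takegoshi theorem of Guan and Zhou \cite{GZ} in the following form. Let $\mathcal D$ be a Stein manifold with a holomorphic submersion $\tau$ onto a disc, and let $\varphi$ be a bounded plurisubharmonic function on $\mathcal D$. Then every square integrable holomorphic top form $\sigma$ on the central fibre extends to a holomorphic family $\sigma_\tau$ of top forms on the fibres, such that the mean of $\int\Omega(\sigma_\tau)e^{-\varphi}$ over the disc is at most $\int\Omega(\sigma)e^{-\varphi}$.

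The next lemma is a version of Berndtsson's theorem \cite{Ber} (cf.\ \cite{BL}). We derive it from the extension theorem as in \cite{GZ}.

\begin{Lemma}\label{convex}
Let $\varphi$ be a bounded plurisubharmonic function on $X_\reg$, and give $\mathcal A(X_a)$ the squared norm $N_a(\eta)=\int_{X_a}\Omega(\eta)e^{-\varphi}$. Let $-t_0<t<0$, and let $\Lambda$ be a bounded linear functional on $\mathcal A(X_t)$. Then the squared norm $\Phi(a)$ of $\Lambda$ on $\mathcal A(X_a)$ is a convex function of $a\in[t,0]$.
\end{Lemma}

\begin{proof}
The function $\Phi$ is non-increasing. It is left continuous by Montel's theorem, applied to forms of norm $1$ on which $\Lambda$ attains its norm. So $\Phi$ is upper semicontinuous, and it suffices to prove convexity on $(t,0)$.

Let $X^\circ$ be the complement in $X$ of the zero set of a non-trivial holomorphic function which vanishes at the singular points. This is a Stein manifold. Let $D$ be a disc with centre $a$ in the strip $t<\re\tau<0$. Since $\rho$ is plurisubharmonic,
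\[
\mathcal D=\{(\tau,x)\in D\times X^\circ\colon\rho(x)<\re\tau\}
\]
is Stein. Given $\sigma\in\mathcal A(X_a)$ with $N_a(\sigma)=1$, let $\sigma_\tau$ be the extension described above. The function $\tau\mapsto\Lambda(\sigma_\tau)$ is holomorphic. By the mean value property and the Cauchy--Schwarz inequality,
\[
|\Lambda(\sigma)|^2\leq\frac1{|D|}\int_D\Phi(\re\tau)\cdot\frac1{|D|}\int_DN_{\re\tau}(\sigma_\tau)\leq\frac1{|D|}\int_D\Phi(\re\tau).
\]
Thus $\Phi(\re\tau)$ is subharmonic, which means that $\Phi$ is convex.
\end{proof}

\begin{Lemma}\label{mono}
Let $u$ be admissible, $\psi=(n+j)u$ and $\sigma\in\mathcal V_j$. Then $B^\psi_t(\sigma)\geq b(\sigma)$ for $-t_0<t<0$.
\end{Lemma}

\begin{proof}
We apply Lemma \ref{convex} with $\varphi=\varphi_l:=\max(\psi,-l)$, where $l$ is so large that $\varphi_l=\psi$ on $U$. For $\Lambda$ we take the weighted inner product with $\sigma$ over $X_t$. On $\mathcal A(X)$ this functional is represented by the weighted Bergman projection $\sigma_l$ of $\mathbf 1_{X_t}\sigma$. For $\eta\in\mathcal A(X)$ and $a\in[t,0]$ we have
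\[
\Phi(a)\geq2\re\Lambda(\eta)-N_a(\eta),
\]
with equality for $(a,\eta)=(t,\sigma)$ and for $(a,\eta)=(0,\sigma_l)$.

The choice $\eta=\sigma$ and \eqref{coarea} show that the right derivative of $\Phi$ at $t$ is at least $-B^\psi_t(\sigma)$. The choice $\eta=\sigma_l$ gives $\Phi(a)-\Phi(0)\geq N_0(\sigma_l)-N_a(\sigma_l)$. By convexity we conclude that
\begin{equation}\label{avg}
\frac1{|a|}\int_a^0B^\psi_{a'}(\sigma_l)\,da'\leq\frac{\Phi(a)-\Phi(0)}{|a|}\leq B^\psi_t(\sigma),\qquad t<a<0 .
\end{equation}
On the other hand, $\sigma-\sigma_l$ is the projection of $\mathbf 1_{X\setminus X_t}\sigma$, so that
\begin{equation}\label{close}
\int_X\Omega(\sigma-\sigma_l)e^{-\varphi_l}\leq\int_{X\setminus X_t}\Omega(\sigma)e^{-\psi}.
\end{equation}

The right-hand side is finite and independent of $l$, and $e^{-\varphi_l}\geq1$. Hence a subsequence of the $\sigma_l$ converges locally uniformly to some $\sigma'\in\mathcal A(X)$. We apply Fatou's lemma to \eqref{avg} and let $a\to0$. This gives $b(\sigma')\leq B_t^\psi(\sigma)$. Fatou's lemma and \eqref{close} give $\int_X\Omega(\sigma-\sigma')e^{-\psi}<\infty$. Near a point of $O$ we have $e^{-\psi}\geq c|z|^{-2(n+j)}$, so the $j$-jet of $\sigma-\sigma'$ vanishes there. Thus $\sigma'-\sigma\in\mathcal J_j$. Since $\sigma\perp\mathcal J_j$, we obtain $b(\sigma)\leq b(\sigma')\leq B^\psi_t(\sigma)$.
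\end{proof}

Together with Lemma \ref{variation} this gives the basic inequality.

\begin{Proposition}\label{key}
Let $u$ be admissible with normal derivative $h$, and let $\sigma\in\mathcal V_j$ have boundary value $s$.
\begin{enumerate}
\item[$(a)$] The section $s$ is of class $W^1$ and $\nabla_{01}s=0$. For every $\eta\in\mathcal H$ with boundary value $s'$ we have $b(\eta,\sigma)=\int_M\langle s',s\rangle dV_\theta$. In particular, $s\neq0$ if $\sigma\neq0$.
\item[$(b)$] We have
\begin{equation}\label{basic}
\int_M\Big(|\nabla_{10}s|^2+\big(R-m(n+j)h\big)|s|^2\Big)dV_\theta\leq0 .
\end{equation}
\end{enumerate}
\end{Proposition}

\begin{proof}
Put $\psi=(n+j)u$. The function $B^\psi_t(\sigma)$ tends to $b(\sigma)$ as $t\to0$, and by Lemma \ref{mono} it is nowhere smaller than this limit. So its derivative is non-positive along some sequence $t_i\to0$. By Lemma \ref{variation},
\begin{equation}\label{levels}
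\int_{M_{t_i}}\big(|\nabla_{10}s_{t_i}|^2+Q|s_{t_i}|^2\big)e^{-\psi}dV_\theta\leq0 .
\end{equation}

By \eqref{nu} the flow of $\nu$ preserves the contact distributions of the level sets. Under our identifications the pseudo-Hermitian structures and connections of $M_t$ converge smoothly to those of $M$. Since $\nabla_{01}s_{t_i}=0$, inequality \eqref{levels} bounds the full horizontal derivatives. Thus the $s_{t_i}$ are bounded in $W^1$. They converge to $s$ weakly in $W^1$ and strongly in $L^2$, and $\nabla_{01}s=0$.

The restrictions of $\eta$ converge weakly to $s'$, which proves (a). Part (b) follows from \eqref{levels} by weak lower semicontinuity, because $Q|_M=R-m(n+j)h$.
\end{proof}

\section{Strict inequality for equivariant Yamabe constants}\label{Sec7}

We first bound $Y_G(M)$ in terms of the orbits in the filling.

\begin{Theorem}\label{main}
Let $M^{2m+1}$, $m\geq1$, be a closed, connected, embeddable, strictly pseudoconvex CR manifold, and let $G$ be a compact group of CR automorphisms. Assume that the normal Stein filling of $M$ contains a $G$-invariant set $O$ of $\kappa$ regular points, $1\leq\kappa<\infty$. Then
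\[
Y_G(M)\leq\kappa^{\frac1{m+1}}\,Y\big(S^{2m+1}\big).
\]
Equality holds if and only if $\kappa=1$ and $M$ is CR equivalent to the sphere.
\end{Theorem}

\begin{proof}
We fix an invariant form $\theta$ and take $u_\delta$ and $h_\delta$ from Proposition \ref{green}.

(1) \emph{The inequality.} The lowest eigenvalue $\lambda$ of $L_\theta-mn\,h_\delta$ is simple and has a smooth positive eigenfunction $v_\delta$. We normalize it by $\|v_\delta\|_p=1$. Since the operator commutes with $G$, the function $v_\delta$ is invariant. Let $\tilde R$ and $\tilde h$ be the curvature and the normal derivative of $u_\delta$ for the form $v_\delta^{2/m}\theta$. By \eqref{conf},
\[
\tilde R-mn\,\tilde h=\lambda\,v_\delta^{-2/m}.
\]
We apply Proposition \ref{key} to this form with $j=0$. Since $\mathcal V_0\neq\{0\}$, inequality \eqref{basic} shows that $\lambda\leq0$. With H\"older's inequality we obtain
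\begin{equation}\label{chain}
Y_G(M)\leq E(v_\delta)\leq mn\int_Mh_\delta v_\delta^2\,dV_\theta\leq mn\|h_\delta\|_n .
\end{equation}
As $\delta\to0$, the upper limit of the right-hand side is at most $2\pi mn\,\kappa^{1/n}=\kappa^{1/n}Y(S)$.

(2) \emph{Equality produces a minimizer.} Assume from now on that $Y_G(M)=\kappa^{1/n}Y(S)$. By \eqref{chain} the $v_\delta$ are bounded in $W^1$. Along a sequence $\delta\to0$ they converge weakly in $W^1$ and strongly in $L^2$ to an invariant function $v\geq0$. We may also assume that $h_\delta\to h$ weakly$^*$ in $L^\infty$, where $h\geq0$ and $\|h\|_n\leq2\pi\kappa^{1/n}$.

Then $\int h_\delta v_\delta^2\to\int hv^2$. Since $Y_G(M)>0$, it follows from \eqref{chain} that $v\neq0$. Moreover,
\[
Y_G(M)\|v\|_p^2\leq E(v)\leq mn\int_Mhv^2\,dV_\theta\leq mn\|h\|_n\|v\|_p^2\leq Y_G(M)\|v\|_p^2 .
\]
So equality holds throughout. In particular, $v$ minimizes the Yamabe quotient among invariant functions. The first variation at $v$ is a $G$-invariant functional which vanishes on invariant functions. By averaging it vanishes identically. Hence $v$ solves the Yamabe equation, and it is smooth and positive.

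Equality in H\"older's inequality shows that $h$ is a positive multiple of $v^{2/m}$. We now replace $\theta$ by $h\theta$. The new form is a minimizer of volume $(2\pi)^n\kappa$, so it has $R=mn$. With respect to it, the normal derivatives of the $u_\delta$ tend weakly$^*$ to $1$.

The spaces $\mathcal V_j$ of the new form do not depend on $\delta$. So we may pass to the limit in \eqref{basic}. For the boundary value $s$ of any $\sigma\in\mathcal V_j$ this gives
\begin{equation}\label{limit}
\int_M|\nabla_{10}s|^2dV_\theta\leq mj\int_M|s|^2dV_\theta .
\end{equation}

(3) \emph{Extremal forms of order $0$.} For $j=0$, inequality \eqref{limit} says that $s$ is parallel in all horizontal directions. Such a section is smooth by hypoellipticity. Since $M$ is connected and the contact distribution is bracket generating, $s$ has constant length, and any two such sections are proportional. By Proposition \ref{key}(a) and \eqref{dim} we get $\kappa=\dim\mathcal V_0=1$.

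Let $\sigma_0\in\mathcal V_0$ have a boundary value $s_0$ of length $1$. The left-hand side of \eqref{ricci} vanishes for $s_0$. So the Ricci tensor is pure trace, and $R=mn$ gives
\[
R_{\alpha\bar\beta}=n\delta_{\alpha\beta}.
\]

(4) \emph{Extremal forms of order $1$.} We have $\dim\mathcal V_1=n+1$, and $\mathcal J_0$ has codimension $1$. Choose $0\neq\sigma_1\in\mathcal V_1\cap\mathcal J_0$ and write its boundary value as $fs_0$. Then $0\neq f\in W^1$, and by \eqref{limit}
\[
\int_M\sum_\alpha\big|\bar Z_\alpha\bar f\big|^2dV_\theta=\int_M|\nabla_{10}(fs_0)|^2dV_\theta\leq m\int_M|f|^2dV_\theta .
\]
Let $g$ be a smooth CR function, extended holomorphically to $X$. Then $g\sigma_1\in\mathcal J_0$ has the boundary value $gfs_0$. Proposition \ref{key}(a) gives
\[
\int_Mgf\,dV_\theta=b(g\sigma_1,\sigma_0)=0 .
\]
Thus $\bar f$ is orthogonal to the kernel of $\square_b$, and so $\lambda_1(\square_b)\leq m$. By Theorem \ref{Obata}, $M$ is CR equivalent to $S$.

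Conversely, equality holds for $M=S$ and $\kappa=1$, since $Y_G(S)=Y(S)$.
\end{proof}

We can now prove the CR Hebey--Vaugon conjecture.

\begin{Corollary}\label{HVconj}
Let $M^{2m+1}$ be a closed, connected, strictly pseudoconvex CR manifold, embeddable if $m=1$. Let $G$ be a compact group of CR automorphisms whose smallest orbit has $k<\infty$ points. If $M$ is not CR equivalent to the sphere, or if $G$ has no fixed point, then
\[
Y_G(M)<k^{\frac1{m+1}}\,Y\big(S^{2m+1}\big).
\]
\end{Corollary}

\begin{proof}
By Lemma \ref{orbit}, Theorem \ref{main} applies with some $\kappa\leq k$. If the strict inequality fails, then $\kappa=k$ and equality holds in Theorem \ref{main}. Hence $k=1$ and $M$ is the sphere.
\end{proof}

\begin{Corollary}\label{exist}
Let $M^{2m+1}$ be a closed, connected, strictly pseudoconvex CR manifold, embeddable if $m=1$.
\begin{enumerate}
\item[$(a)$] Every compact group of CR automorphisms of $M$ preserves a pseudo-Hermitian form of constant Webster scalar curvature.
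\item[$(b)$] If $M$ is not CR equivalent to the sphere, then some form of constant Webster scalar curvature is preserved by all CR automorphisms of $M$.
\end{enumerate}
\end{Corollary}

\begin{proof}
On the sphere we conjugate the group into ${\rm U}(n)$ and use the standard form. In all other cases (a) follows from Corollary \ref{HVconj} and Theorem \ref{HoThm}. If $M$ is not the sphere, its full group of CR automorphisms is compact by Schoen's theorem \cite{Sch}. So (b) follows from (a).
\end{proof}

\section{Examples}\label{Sec8}

The first example has only umbilical points on its smallest orbits. The second shows that the hypothesis in dimension $3$ is needed.

\begin{Example}
Let $m\geq2$, and let $P(z,w)$ be a real polynomial on $\CC^m\times\CC$ which is even in $z$ and vanishes to order at least $6$ along $\{z=0\}$. For small $\varepsilon$ the equation
\[
|z|^2+|w|^2+\varepsilon P(z,w)=1
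\]
defines a strictly pseudoconvex hypersurface $M$ close to the unit sphere. The group $G=\{\pm1\}$ acts on the variable $z$, and its fixed points form the circle $\{z=0,\ |w|=1\}$. Along this circle $M$ has the same $5$-jet as the sphere, so the Chern tensor vanishes there. The order of vanishing can be made as large as we wish by the choice of $P$.

The expansion in \cite{JL3} gives no information at these points, and $M$ need not be spherical near them. By Corollary \ref{HVconj} we still have $Y_G(M)<Y(S^{2m+1})$, unless $M$ is CR equivalent to the sphere.
\end{Example}

\begin{Example}
The Rossi spheres are non-embeddable deformations of the standard CR structure on $S^3$. Cheng, Malchiodi and Yang \cite{CMY2} show that, for small deformation parameter, their Yamabe constant equals $Y(S^3)$ and is not attained. So Corollary \ref{HVconj} fails for them, already for the trivial group. Our method needs a filling, and it does not decide whether Corollary \ref{exist} holds for non-embeddable $3$-manifolds.
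\end{Example}

\end{document}
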